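\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Assumption}[Theorem]{Assumption}
\newcommand{\prob}{\mathbb P}
\newcommand{\expec}{\mathbb E}
\newcommand{\vep}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\Sp}{\mathcal S}
\newcommand{\MM}{\mathscr M}
\newcommand{\bb}{\boldsymbol\beta}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}
\newcommand{\convd}{\stackrel{d}{\longrightarrow}}
\newcommand{\Op}{O_{\prob}}

\title{Scaling limits of minimal spanning trees\\ for random graphs with general and power-law degrees}
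\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give independent continuous weights to the edges of a supercritical random graph with prescribed degrees $d_1,\dots,d_n$. Under a mild condition on the tail of the degrees, we prove that the minimal spanning tree of the giant component, with distances divided by
\[
\sum_i d_i(d_i-1)\Big/\Big(\sum_i d_i(d_i-1)(d_i-2)\Big)^{2/3},
\]
converges in the Gromov--Hausdorff--Prokhorov sense. The limit depends only on the rescaled largest degrees. For degrees with a finite third moment, and in particular for random regular graphs of every degree $d\ge3$, it is the scaling limit of the minimal spanning tree of the complete graph. For power-law degrees with exponent $\tau\in(3,4)$, distances are of order $n^{(\tau-3)/(\tau-1)}$ and the limit has Hausdorff dimension $(\tau-1)/(\tau-3)$. This proves the strong disorder prediction of Braunstein et al.\ for all $\tau>3$. The proof recovers the metric from cluster sizes and uses no metric scaling limit of critical random graphs.
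\end{abstract}

\noindent{\bf MSC2020 subject classification.} 60C05, 05C80, 60K35.

\section{Introduction}

Assign i.i.d.\ continuous weights to the edges of a connected graph. The minimal spanning tree (MST) is the spanning tree of least total weight. By Kruskal's algorithm, its edges below a given weight span the percolation clusters at that level, so its global shape is formed while percolation crosses the critical window. Building on the description of this window for the Erd\H os--R\'enyi graph \cite{Ald97}, Addario-Berry, Broutin, Goldschmidt and Miermont proved the following.

\begin{Theorem}[MST of the complete graph \cite{ABGM}]\label{thm-ABGM}
The MST of the complete graph on $n$ vertices, with graph distances divided by $n^{1/3}$ and with the uniform probability measure on its vertices, converges in distribution in the Gromov--Hausdorff--Prokhorov (GHP) topology to a compact measured real tree $\MM$.
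\end{Theorem}

Heavy-tailed degrees change the critical window. For rank-1 inhomogeneous random graphs with power-law exponent $\tau\in(3,4)$, the critical clusters have size of order $n^{(\tau-2)/(\tau-1)}$ and are encoded by a thinned L\'evy process \cite{BHL}. Van der Hofstad, Kliem and van Leeuwaarden \cite{HKL} used that process to find the tail of the largest cluster. A main motivation for this theory is the prediction of Braunstein et al.\ \cite{Bra} on optimal paths in strong disorder, which are the paths of the MST. For random graphs with prescribed power-law degrees, they predicted lengths of order $n^{1/3}$ when $\tau>4$ and $n^{(\tau-3)/(\tau-1)}$ when $\tau\in(3,4)$. In this paper we prove this prediction, and we show that the thinned L\'evy process determines the scaling limit of the whole tree.

\subsection{Random graphs with given degrees}

For each $n$, let $d_1\ge\dots\ge d_n\ge0$ be integers with even sum $\ell$. The configuration model $\CM(d)$ gives $d_i$ half-edges to vertex $i$ and matches all half-edges uniformly. Conditionally on having no loops or multiple edges, it is the uniform simple graph with these degrees. Write $(x)_k=x(x-1)\cdots(x-k+1)$ and
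\begin{equation}\label{ab}
b_n=\Big(\sum_i(d_i)_3\Big)^{1/3},\qquad a_n=\frac1{b_n^2}\sum_i(d_i)_2 .
\end{equation}

\begin{Assumption}[Degrees]\label{ass}
There are constants $c,C,x_0>0$ such that, for all large $n$,
\begin{itemize}
\item[{\rm(A1)}] $\sum_i d_i^2\le Cn$ and $\sum_i d_i(d_i-2)\ge cn$;
\item[{\rm(A2)}] $x\sum_{i:\,d_i>x}d_i^2\le C\sum_{i:\,d_i\le x}d_i^3$ for all $x\ge x_0$.
\end{itemize}
Moreover,
\begin{itemize}
\item[{\rm(A3)}] $d_i/b_n\to\beta_i$ for each fixed $i$.
\end{itemize}
\end{Assumption}

We write $\bb=(\beta_i)_{i\ge1}$ and $\kappa=1-\sum_i\beta_i^3\ge0$. Condition (A1) asks for finite variance and supercriticality. Given (A1), condition (A2) holds when the third moment is bounded, and for power laws with any exponent $\tau>3$. Condition (A3) always holds along a subsequence.

Let $T_n$ be the MST of the largest component, with its graph distance and the uniform probability measure on its vertices. We write $sT_n$ when distances are multiplied by $s$. The GHP distance between two compact metric probability spaces is the infimum, over isometric embeddings in a common space, of the larger of their Hausdorff and Prokhorov distances. It defines a Polish space; see \cite{ABGM}. Finally, put
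\[
\alpha=1/(\tau-1),\qquad \eta=(\tau-3)/(\tau-1).
\]

\subsection{Known scaling limits}

To our knowledge, the closest earlier results are the following two.

Addario-Berry and Sen \cite{AS} proved that $n^{-1/3}T_n\convd6^{1/3}\MM$ for the random $3$-regular graph. Their proof compares this graph with the kernel of a critical Erd\H os--R\'enyi component, which is special to degree three. They left general degree sequences open, including $d$-regular graphs with $d\ge4$.

Bhamidi and Sen \cite{BS} treated rank-1 graphs with $\tau\in(3,4)$, in which edges are independent. They proved Gromov--Hausdorff convergence of $n^{-\eta}T_n$ and showed that the limit has Minkowski dimension $1/\eta$. Their theorem does not cover the configuration model, the mass measure or the Hausdorff dimension.

The tree $\MM$ has Minkowski dimension $3$ by \cite{ABGM} and Hausdorff dimension $3$ by \cite{BM}.

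\subsection{Main results}

\begin{Theorem}[Universality of the MST]\label{thm-main}
Under Assumption \ref{ass}, both for the configuration model and for the uniform simple graph,
\[
a_n^{-1}T_n\convd\MM^{\bb}
\]
in the GHP topology. The limit is a compact real tree with a non-atomic probability measure, and its law depends only on $\bb$. Moreover, $\MM^{\boldsymbol0}$ has the law of $\MM$.
\end{Theorem}

By passing to subsequences, (A1) and (A2) alone imply that the diameter of $T_n$ and the distance between two uniform vertices are both of exact order $a_n$ in probability.

\begin{Theorem}[Dimension of the limit]\label{thm-dim}
If $\kappa>0$, then $\MM^{\bb}$ has Hausdorff and Minkowski dimension $3$ almost surely. If $\kappa=0$ and $\beta_i=i^{-\alpha+o(1)}$ with $\tau\in(3,4)$, then both dimensions equal $(\tau-1)/(\tau-3)$ almost surely.
\end{Theorem}

\begin{Corollary}[The standard models]\label{cor}
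The following limits hold in the GHP topology.
\begin{itemize}
\item[{\rm(a)}] Suppose that the empirical degree distribution converges, together with its third moment, to the law of $D$, where $\expec[D(D-2)]>0$. Then
\[
n^{-1/3}T_n\convd \expec[(D)_2]\,\expec[(D)_3]^{-2/3}\,\MM .
\]
For the random $d$-regular graph, $d\ge3$, the constant is $\big(d(d-1)/(d-2)^2\big)^{1/3}$.
\item[{\rm(b)}] Let the degrees be i.i.d.\ copies of $D$, up to a parity correction, where $\expec[D(D-2)]>0$ and $\prob(D>x)\sim c_Fx^{1-\tau}$. If $\tau=4$, then $n^{-1/3}(c_F\log n)^{2/3}T_n\convd\expec[(D)_2]\MM$. If $\tau\in(3,4)$, then
\[
n^{-\eta}T_n\convd\expec[(D)_2]\,c_F^{-2\alpha}Z^{-2/3}\MM^{\bb},\qquad Z=\sum_i\Gamma_i^{-3\alpha},\quad\beta_i=Z^{-1/3}\Gamma_i^{-\alpha},
\]
where $\Gamma_1<\Gamma_2<\cdots$ are the points of a rate one Poisson process.
\item[{\rm(c)}] Consider the Norros--Reittu graph of \cite{BHL,HKL}, with edge probabilities $1-\exp(-w_iw_j/\sum_kw_k)$ and $w_i=[1-F]^{-1}(i/n)$. Suppose that $1-F(x)\sim c_Fx^{1-\tau}$ with $\tau\in(3,4)$, and that $W\sim F$ has $\expec[W^2]>\expec[W]$. Then the last display holds with $\expec[W^2]$ in place of $\expec[(D)_2]$ and $i$ in place of $\Gamma_i$.
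\end{itemize}
\end{Corollary}

We do not treat $\tau\le3$, and we do not claim that (A2) is necessary.

\paragraph{Distances from cluster sizes.}
Measure time $\lambda$ in units of the critical window. The edges that arrive during $(-2L,-L]$ form a uniform sample, of density about $L/a_n$, of the edges present at time $-L$. For large $L$ the relevant clusters at time $-L$ are trees, so the MST does not depend on the order of their edges. The length of an MST path is therefore about $a_n/L$ times the number of its edges that arrive during $(-2L,-L]$. This number can be computed after contracting the clusters at time $-2L$, and its law then involves only their sizes.

Encoding lengths by random marks is an idea of Aldous and Pitman \cite{AP}, and Broutin and Marckert \cite{BM} construct $\MM$ from an encoding of the coalescent. Contracting subcritical clusters is the basis of \cite{BBBSW,BDHS,BBN}, where distances inside the contracted clusters have to be controlled. We need no asymptotics for those distances.

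\section{Overview of the proofs}\label{sec-overview}

We show that the MST of a cluster in the critical window converges, and that what is added later is short and evenly spread. The decomposition into scales follows \cite{ABR}, and the use of exchangeability for the mass follows \cite{ABGM,AS}. Except in Section \ref{sec-completion}, we work with the configuration model.

We drop the index $n$ from $a_n,b_n,T_n$. Paths are self-avoiding, and whp means with probability tending to one. The constants $c,C$ may change from line to line. They depend only on the constants in Assumption \ref{ass} and in the hypotheses of the statement being proved. We write $o_k(1)$ for a quantity with $\lim_{k\to\infty}\limsup_{n\to\infty}|o_k(1)|=0$.

\subsection{Scales and the percolation process}

\paragraph{Scales.} Let
\[
S(x)=\sum_{i:\,d_i\le x}d_i^3,\qquad \phi(u)=\frac1n\sum_id_i^2\min(1,ud_i).
\]
Then $n\phi'(u)=S(1/u)$ almost everywhere, and (A2) says that $n\phi(u)\asymp uS(1/u)$ for $u\le1/x_0$. Hence $S(2x)\le CS(x)$ for $x\ge x_0$, and there is $\gamma>0$ such that
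\begin{equation}\label{scaling}
t^\gamma\phi(u)\le\phi(tu)\le t\phi(u)\qquad(t\ge1,\ tu\le1/x_0).
\end{equation}
In particular $\sum_{d_i>x}d_i^2\le n\phi(1/x)\le Cnx^{-\gamma}$. By (A1), we may thus enlarge $x_0$ so that at least $cn$ vertices have $3\le d_i\le x_0$. It follows that $\ell\asymp n$, that $\nu:=\sum_i(d_i)_2/\ell\in[1+c,C]$, and that
\[
b^3\asymp\sum_id_i^3,\qquad \phi(1/b)\asymp b^2/n\asymp1/a,\qquad cn^{\gamma/3}\le a\le Cn^{1/3},\qquad d_1\le Cb=o(\sqrt n).
\]

Put $\bar\vep=1/\log\log n$. For $1/a\le\vep\le\bar\vep$, define $\theta=\theta(\vep)$ by $\phi(\theta)=\vep$, and let $N(\vep)=n\vep\theta^2$. At relative distance $\vep$ above the critical point, $\theta$ will be the density of the giant, and $N(\vep)$ the number of balls of radius $1/\vep$ needed to cover it. With $\lambda=a\vep$, \eqref{scaling} gives
\begin{equation}\label{theta}
c\lambda\le b\theta\le C\lambda^{1/\gamma},\qquad c\vep^{1/\gamma}\le\theta\le C\vep,\qquad N(\vep)\asymp\lambda(b\theta)^2 .
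\end{equation}

\paragraph{The percolation process.}
Give the half-edges i.i.d.\ uniform labels in $[0,1]$. List them by increasing label, and pair the first with the second, the third with the fourth, and so on. The weight of an edge is the larger of its two labels. This produces a uniform matching with uniformly ordered edges, so the MST has the right law.

Let $G(p)$ consist of the edges of weight at most $p$, let $g(p)$ be its degree sequence, and let $\FF_p$ be generated by these edges and their weights. Half-edges not used by $G(p)$ are \emph{free}. For a component $\CC$, let $f(\CC)$ be its number of free half-edges and let $\vol(\CC)=\sum_{i\in\CC}d_i$.

The construction is invariant under permutations of the half-edges. Hence, given $g(p)$, the graph $G(p)$ is $\CM(g(p))$. Given $\FF_p$, the later edges arise by successively pairing uniform free half-edges. We set
\[
p_c=1/\nu,\qquad p(\lambda)=p_c(1+\lambda/a),\qquad G^\lambda=G(p(\lambda)),
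\]
and say that an edge of weight $p(\lambda)$ \emph{arrives at time} $\lambda$.

Below, $g$ always denotes a degree sequence with $g_i\le d_i$. We write $\ell_g=\sum_ig_i$ and
\[
\nu_g=\frac1{\ell_g}\sum_i(g_i)_2=1+\frac1{\ell_g}\sum_ig_i(g_i-2).
\]
We call $g$ \emph{regular up to} $x_1$ if $\sum_{d_i\le x}(g_i)_3\ge cS(x)$ for $x_0\le x\le x_1$. This implies $\ell_g\ge cn$.

\begin{Lemma}[Percolated degrees]\label{lem-deg}
Whp, for all $p\in[p_c/2,(1+p_c)/2]$, the sequence $g=g(p)$ is regular up to $\infty$, and at least $cn$ vertices have $1\le g_i<d_i$. For any deterministic set of $O(\log n)$ such $p$, whp at all of them,
\begin{align*}
\sum_ig_i&=p\ell+o(b^2),&\sum_i(g_i)_2&=p^2\nu\ell+o(b^2),\\
\sum_ig_i(d_i-g_i)&=p(1-p)\nu\ell+o(b^2),&\sum_i(g_i)_3&=p^3b^3+o(b^3).
\end{align*}
In particular, $\nu_g=1+(\lambda+o(1))/a$ when $p=p(\lambda)$.
\end{Lemma}

\begin{proof}
Apart from one half-edge, whose effect is negligible, the $g_i(p)$ are independent ${\rm Bin}(d_i,p)$ variables. The first three sums have variance $O(b^3)$ and the fourth has variance $O(b^5)$, so Chebyshev's inequality applies.

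By monotonicity it suffices to check regularity at $p_c/2$. There $\sum_{d_i\le x}(g_i)_3$ has mean at least $cS(x)$ and variance at most $Cx^2S(x)$. It is below half its mean with probability at most $Cx^2/n$. The sum of these probabilities over $x=2^jx_0\le2\max(d_1,x_0)$ is $o(1)$, and the bound $S(2x)\le CS(x)$ handles the other $x$. Finally, whp $cn$ vertices have one label below $p_c/2$ and another above $(1+p_c)/2$.
\end{proof}

\subsection{Few long paths and the growing giant}

\begin{Proposition}[Few long paths]\label{prop-paths}
Let $\ell_g\ge cn$ and $1\le R\le n^{2/5}$. In $\CM(g)$,
\begin{equation}\label{pairs}
\expec\sum_{u,v}d_ud_v\ind{\dist(u,v)\le R}\le Cn\sum_{j=0}^R\nu_g^j .
\end{equation}
Suppose further that $1/a\le\vep\le\bar\vep$, that $\nu_g\le1+2\vep$ and that $g$ is regular up to $1/\theta(\vep)$. Put $r=\lceil1/\vep\rceil$. Then:
\begin{itemize}
\item[{\rm(a)}] the expected number of paths with $R$ vertices that can be prolonged by $r$ edges at each end is at most $Cn\theta^2\nu_g^R$;
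\item[{\rm(b)}] the probability that there is a path with $R+3r$ edges is at most $CN(\vep)\nu_g^R$.
\end{itemize}
\end{Proposition}

This is proved in Section \ref{sec-paths}. Taking $\vep$ to be a large multiple of $1/a$ and using Lemma \ref{lem-deg} and \eqref{theta}, we obtain two facts about the window.
\begin{itemize}
\item[(W1)] Fix $\lambda\in\mathbb R$ and $\delta>0$. Only $\Op(a)$ edges of $G^\lambda$ can be prolonged by $\delta a$ edges at each end. Hence the longest path has length $\Op(a)$, and only $\Op(1)$ components contain a path of length $\delta a$.
\item[(W2)] Fix $\delta>0$. The probability that $G^{-L}$ contains a path of length $\delta a$ is $o_L(1)$.
\end{itemize}

We follow the process beyond the window along the times $\lambda_k=(1+\varrho)^k$, where $\varrho>0$ is a small constant. Put $\vep_k=\lambda_k/a$, $p_k=p(\lambda_k)$, $\theta_k=\theta(\vep_k)$ and $N_k=N(\vep_k)$. Let $K=O(\log n)$ be the last index with $\vep_K\le\bar\vep$. Let $\CC_k$ be the component of $G(p_k)$ with the most free half-edges, ties being broken by vertex labels, and let $T_k$ be its MST. Let $H_k$ be $G(p_{k+1})$ with the vertices of $\CC_k$ deleted.

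\begin{Proposition}[The growing giant]\label{prop-giant}
If $\varrho$ is small enough, then with probability $1-o_{k_0}(1)$ we have $\CC_{k_0}\subseteq\dots\subseteq\CC_K$ and, for all $k_0\le k\le K$,
\begin{itemize}
\item[{\rm(a)}] $f(\CC_k)\ge cn\theta_k$ and $|\CC_k|\le Cn\theta_k$;
\item[{\rm(b)}] every path in $H_k$ has length at most $k^2/\vep_k$;
\item[{\rm(c)}] the components of $H_k$ satisfy $\sum_\CC\vol(\CC)^2\le k^2n/\vep_k$.
\end{itemize}
\end{Proposition}

This is proved in Section \ref{sec-giant}. Note that $k^2n/\vep_k=(k^2/N_k)(n\theta_k)^2$ and $N_k\ge c\lambda_k^3$, so the sum in (c) is much smaller than $f(\CC_k)^2$.

\subsection{The tree inside and beyond the window}

We equip the MST of a component of $G(p)$ with the uniform probability measure on its free half-edges, each placed at its vertex.

\begin{Proposition}[Beyond the window]\label{prop-beyond}
There are constants $\delta_n\to0$ such that, with probability $1-o_{k_0}(1)$, for all $k_0\le k\le K$,
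\begin{itemize}
\item[{\rm(a)}] $T$ is covered by $k^2N_k$ balls of radius $Ck^2/\vep_k+\log^5n$;
\item[{\rm(b)}] the proportion of pairs of vertices of $T$ at distance at most $1/\vep_k$ is at most $Ck^4/N_k+\delta_n$.
\end{itemize}
Moreover, for every $\delta>0$,
\begin{equation}\label{approx}
\prob\big(d_{\rm GHP}(a^{-1}T,a^{-1}T_k)>\delta\big)=o_k(1).
\end{equation}
\end{Proposition}

Given $G^\lambda$, choose a component $\CC^\lambda$ with probability proportional to $f(\CC)^2$, and let $T^\lambda$ be its MST.

\begin{Proposition}[Inside the window]\label{prop-window}
For fixed $\lambda>0$, the space $a^{-1}T^\lambda$ converges in distribution in the GHP topology. The law of the limit depends only on $\bb$ and $\lambda$.
\end{Proposition}

These two propositions are proved in Sections \ref{sec-beyond} and \ref{sec-window}.

\subsection{Completion of the proofs}\label{sec-completion}

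We use the following standard principle several times. Let $X_n$ take values in a complete separable metric space. Suppose that for every $\delta>0$ there is a sequence $X_n^\delta$ that converges in distribution and satisfies $\limsup_n\prob(\dist(X_n,X_n^\delta)>\delta)\le\delta$. Then $X_n$ converges in distribution, and its limit is the limit of these limits as $\delta\to0$.

\paragraph{Proof of Theorem \ref{thm-main}: the configuration model.}
By Proposition \ref{prop-giant}, $\CC^{\lambda_k}=\CC_k$ with probability $1-o_k(1)$. So \eqref{approx} and Proposition \ref{prop-window} show that $a^{-1}T$ converges. Any two degree sequences can be treated with the same $\varrho$, so the limit depends only on $\bb$. It is a real tree because it is a limit of trees with vanishing edge lengths. Its measure has no atoms by Proposition \ref{prop-beyond}(b).

\paragraph{Proof of Theorem \ref{thm-main}: simple graphs.}
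It suffices to argue along subsequences on which the empirical degree distribution converges. Its second moment then converges as well, by uniform integrability. The graph is simple with probability bounded away from zero \cite[Chapter 7]{Hof}, so the approximation of $T$ by $T^{\lambda_k}$ survives the conditioning. It remains to show that $T^\lambda$ is asymptotically independent of simplicity.

A \emph{defect} is a loop or a pair of parallel edges. Let $Z$ count the defects whose vertices have degree at most $x$. Other defects exist with probability $O(x^{-\gamma})$. For fixed $x$, the usual moment computation \cite[Chapter 7]{Hof} gives $\expec\binom Zj\to\omega^j/j!$ for some $\omega<\infty$.

We can condition on half-edges $h,h'$ being paired by exchanging the labels of $h'$ and of the current partner of $h$. Repeating this, we can condition on $j$ given compatible defects by changing only edges at their vertices. These vertices and their neighbours lie in components of $G^\lambda$ of volume $\Op(1)$, since the local limit of $G^\lambda$ is a non-degenerate critical branching process. Thus $T^\lambda$ can be coupled to be unchanged whp, uniformly in the given defects.

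It follows that $\expec[F(T^\lambda)\binom Zj]-\expec[F(T^\lambda)]\,\expec\binom Zj\to0$ uniformly over functions $|F|\le1$. The Bonferroni inequalities give the same with $\ind{Z=0}$ in place of $\binom Zj$. Now let $x\to\infty$.

\paragraph{Proof of Theorem \ref{thm-main}: the case $\bb=\boldsymbol0$.}
Fix $t>1$. Given its degrees, $G(n,t/n)$ is a uniform simple graph. Its degrees satisfy Assumption \ref{ass} in probability, with $\bb=\boldsymbol0$ and $a\sim n^{1/3}$. So the MST $T'$ of its giant satisfies $n^{-1/3}T'\convd\MM^{\boldsymbol0}$.

Realise $G(n,t/n)$ as the edges of weight at most $t/n$ in the complete graph. Then $T'$ is a subtree of the MST of the complete graph. The other components of $G(n,t/n)$ have size $O(\log n)$ whp. Start from one of them and repeatedly absorb the component reached by the lightest outgoing edge. These edges belong to the MST, and by symmetry each step reaches the giant with probability at least $|T'|/n$. Hence whp every vertex is within distance $O(\log^2n)$ of $T'$. The limiting proportion of vertices in $T'$ tends to $1$ as $t\to\infty$. By Theorem \ref{thm-ABGM}, $\MM^{\boldsymbol0}$ has the law of $\MM$. \qed

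\paragraph{Proof of Theorem \ref{thm-dim}.}
Let $\mathfrak d$ be the claimed dimension. For fixed $t\ge1$,
\[
a\phi(t/b)\asymp\sum_i(d_i/b)^2\min(1,td_i/b).
\]
If $\kappa>0$, then the sum lies between $\kappa t/2$ and $Ct$ for large $n$. If $\kappa=0$, then $n=o(b^3)$, because $cn$ vertices have degree in $[3,x_0]$. In that case $\sum_i(d_i/b)^3\to\sum_i\beta_i^3$, and the sum converges to $\sum_i\beta_i^2\min(1,t\beta_i)=t^{\tau-3+o(1)}$. In both cases \eqref{theta} gives $\log N_k/\log\lambda_k=\mathfrak d+o_k(1)$.

We pass to the limit in Proposition \ref{prop-beyond} by the portmanteau theorem. Let $\mu$ be the measure on $\MM^{\bb}$. Almost surely, as $k\to\infty$, the space is covered by $\lambda_k^{\mathfrak d+o(1)}$ balls of radius $Ck^2/\lambda_k$, and
\[
\mu\otimes\mu\{(u,v):\dist(u,v)<1/\lambda_k\}\le\lambda_k^{-\mathfrak d+o(1)} .
\]
The first bound shows that the upper Minkowski dimension is at most $\mathfrak d$. The second shows that $\mu$ has finite $s$-energy for every $s<\mathfrak d$, so the Hausdorff dimension is at least $\mathfrak d$. \qed

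\paragraph{Proof of Corollary \ref{cor}.}
In (a) we have $d_1=o(n^{1/3})$, so $\bb=\boldsymbol0$, and the constant comes from \eqref{ab}.

For (b) and (c), suppose that the ordered degrees satisfy
\begin{equation}\label{power}
d_i\le C(n/i)^\alpha\ \text{ for all }i,\qquad d_i\ge c(n/i)^\alpha\ \text{ for }i\le cn .
\end{equation}
For large $x_0$ and $x_0\le x<d_1$, the left side of (A2) is then at most $Cnx^{4-\tau}$ and $S(x)\ge cnx^{4-\tau}$. So (A2) holds. By Skorokhod's representation along subsequences, Theorem \ref{thm-main} also applies to random degrees for which these constants are tight.

In (b), \eqref{power} holds with tight constants by the quantile representation, and $(d_i/(c_Fn)^\alpha)_i\convd(\Gamma_i^{-\alpha})_i$. For $\tau<4$, dominated convergence gives $b^3/(c_Fn)^{3\alpha}\convd Z$ jointly with this. For $\tau=4$, we have $b^3\sim c_Fn\log n$ in probability, and hence $\bb=\boldsymbol0$.

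In (c), the graph is asymptotically equivalent to the generalized random graph \cite{Jan}, which is uniform given its degrees \cite{BDM}. By Chernoff's bound, whp every vertex with $w_i\ge\log^2n$ has degree $(1+o(1))w_i$ and the others have degree at most $2\log^2n$. For integers $1\le x\le4\log^2n$, the number of degrees above $x$ has mean of order $nx^{1-\tau}$, and variance $O(n)$ by the Efron--Stein inequality. So \eqref{power} holds whp. The degree distribution converges to the mixed Poisson law with mixing variable $W$. Dominated convergence now gives $\ell\sim n\expec[W]$, $\sum_i(d_i)_2\sim n\expec[W^2]$ and $b^3\sim(c_Fn)^{3\alpha}\sum_ii^{-3\alpha}$. \qed

\section{Few long paths: Proof of Proposition \ref{prop-paths}}\label{sec-paths}

Any $j\le n^{2/5}$ disjoint pairs of half-edges are all present in $\CM(g)$ with probability
\begin{equation}\label{present}
\prod_{i=1}^j(\ell_g-2i+1)^{-1}\le2\ell_g^{-j}.
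\end{equation}
Paths with $j\ge1$ edges thus contribute at most $2(\sum_id_ig_i)^2\nu_g^{j-1}/\ell_g\le Cn\nu_g^{j-1}$ to \eqref{pairs}, and the diagonal contributes $O(n)$. This proves \eqref{pairs}. Part (b) follows from (a) and Markov's inequality, since a path with $R+3r$ edges contains at least $r$ of the paths counted in (a).

For (a), there are at most $(\nu_g\ell_g)^R$ ways to choose $R$ vertices with an ordered pair of half-edges at each. Fix such a choice and condition on the $R-1$ pairings that make it a path $P$. Let $h_1,h_2$ be the two outer half-edges. By \eqref{present}, it suffices to show that $P$ can be prolonged by $r$ edges through both $h_1$ and $h_2$ with conditional probability at most $C\theta^2$.

\paragraph{Step 1: A dominating branching process.}
Define an offspring variable $X\ge0$ by
\[
\prob(X=j)=\frac1{\ell_g-7n\vep}\sum_{i:\,g_i=j+1}g_i,\qquad j\ge1 .
\]
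These numbers sum to at most one, since the number of vertices with $g_i=1$ is $\sum_{g_i\ge3}g_i(g_i-2)-(\nu_g-1)\ell_g\ge cn$. We have $\expec X\le\bar\nu:=1+C\vep$ and $\expec X^2\le Cb^3/n$. Let $(Z_j)$ be the branching process with this offspring law and $Z_0=1$. For $j\le r$,
\begin{equation}\label{GW}
\expec Z_j\le C,\qquad\expec Z_j^2\le Crb^3/n .
\end{equation}

We claim that $z_j=\prob(Z_j>0)$ satisfies $z_{r-1}\le C\theta$. For $\theta\le z\le1/x_0$, regularity gives
\[
\expec[(1-z)^X-1+zX]\ge\tfrac13z^2\,\expec[(X)_2\ind{X\le1/z}]\ge cz^2S(1/z)/n\ge cz\phi(z).
\]
The left side increases in $z$, so the final bound extends to $z\le1$. Hence
\[
z_{j+1}\le z_j\big(1+C\vep-c\phi(z_j)\big)\qquad\text{when }z_j\ge\theta .
\]
Let $B$ be a large constant. By \eqref{scaling}, the term $C\vep$ is negligible when $z_j\ge B\theta$. The sequence therefore spends at most $C/\phi(z)$ steps in $[z,2z]$, for each $z\ge B\theta$. Summing over $z=2^iB\theta$, it falls below $B\theta$ within $CB^{-\gamma}/\vep+C\le r-1$ steps. This proves the claim.

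\paragraph{Step 2: The first arm.}
Explore breadth-first from $h_1$, which is active and has generation $0$. In each step, reveal the partner of an active half-edge of lowest generation.
\begin{itemize}
\item If the partner lies at a new vertex outside $P$, the other half-edges of that vertex become active, in the next generation.
\item If the partner lies on $P$, nothing is added.
\item If the partner is active, we declare a \emph{collision}.
\end{itemize}
The exploration \emph{succeeds}, and stops, at a collision, when generation $r-1$ is reached, or after $\lceil n\vep\rceil$ steps. If it runs out of active half-edges before that, then $P$ cannot be prolonged by $r$ edges through $h_1$.

At most $3n\vep$ pairs are revealed in this and the next step, counting those of $P$. So the number of half-edges added in a step is conditionally dominated by $X$, and the explored tree embeds in the branching process. By \eqref{GW}, the expected number of steps is at most $Cr$. Generation $j$ takes at most $Z_j$ steps, during which at most $Z_j+Z_{j+1}$ half-edges are active. The probability of success is therefore at most
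\[
\frac Cn\sum_{j<r}\expec[Z_j(Z_j+Z_{j+1})]+z_{r-1}+\frac{Cr}{n\vep}\le C\theta+\frac{Cr^2b^3}{n^2}\le C\theta .
\]
Here we used $b^3\ge cn$, $r\le Cn/b^2$ and $1/b\le C\theta$.

Let $A_1$ be the number of half-edges left active. The sum of $\bar\nu^{-\text{generation}}$ over the active half-edges is a supermartingale, so $\expec A_1\le C$. Also, $h_2$ is found as a partner with probability at most $Cr/n$.

\paragraph{Step 3: The second arm.}
If $h_2$ is still unpaired, explore from it in the same way, counting a pairing with one of the $A_1$ leftover half-edges as a collision too. Again, success is necessary for a prolongation. Given the first exploration, it has probability at most $C\theta+CrA_1/n$. Both prolongations therefore exist with probability at most $C\theta^2+Cr/n$. Since $r/n\le C/b^2\le C\theta^2$, the proof is complete. \qed

\section{The growing giant: Proof of Proposition \ref{prop-giant}}\label{sec-giant}

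\subsection{An exploration process}\label{sec-explore}

We explore with exponential clocks, in the manner of \cite{AL,JL}. Let $g$ be regular up to $\infty$, and let $\xi_i$ be independent exponential variables with rates $g_i$. Vertex $i$ is discovered at time $\xi_i$. The unpaired half-edges of discovered vertices are \emph{active}, and $A(u)$ is their number at time $u$. When $A>0$, one of them is designated.

A vertex discovered while $A=0$ is the \emph{root} of a new component. Otherwise a uniform one of its half-edges is paired with the designated half-edge. In addition, the designated half-edge is paired with each other active half-edge at rate one, and $s(u)$ counts these pairings. Every partner is uniform among the unpaired half-edges, so this builds $\CM(g)$, one component at a time. Put
\[
Y(u)=\sum_i(g_i-2)\ind{\xi_i\le u},\qquad U(u)=\sum_ig_i(g_i-2)\ind{\xi_i>u},\qquad y(u)=\expec Y(u).
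\]
Then $y'(u)=\expec U(u)$, and
\begin{equation}\label{active}
A=Y-2s+2\,\#\{\text{roots}\}.
\end{equation}
If the current root was discovered at time $v_0$, then $A(u)\le2+Y(u)-Y(v_0-)$. Hence
\begin{equation}\label{surplus}
\expec s(u)\le u\Big(2+2\,\expec\sup_{v\le u}|Y(v)|\Big).
\end{equation}
For real $w_i$, symmetrisation followed by Doob's inequality gives
\[
\expec\sup_{v\le u}\Big|\sum_iw_i\big(\ind{\xi_i\le v}-\prob(\xi_i\le v)\big)\Big|^2\le16\sum_iw_i^2\,\prob(\xi_i\le u).
\]
In particular,
\begin{equation}\label{conc}
\expec\sup_{v\le u}|Y(v)-y(v)|^2\le Cub^3,\qquad\expec\sup_{v\ge0}|U(v)-y'(v)|^2\le Cb^4 .
\end{equation}

Finally, with $\Delta=\sum_ig_i(g_i-2)$,
\begin{equation}\label{drift}
\e^uy'(u)=\Delta-\Psi(u),\qquad\Psi(u)=\sum_{i:\,g_i\ge3}g_i(g_i-2)\big(1-\e^{-(g_i-1)u}\big).
\end{equation}
The function $\Psi$ is concave, and $\Psi'(u)\ge cS(1/u)$ by regularity. Thus
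\begin{equation}\label{Psi}
cn\phi(u)\le u\Psi'(u)\le\Psi(u)\le n\phi(u)\qquad(u\le1/x_0).
\end{equation}

\subsection{One scale}

\begin{Lemma}[A component with subcritical complement]\label{lem-one}
Let $\vep\le\bar\vep$, and let $\lambda=a\vep$ exceed a large constant. Suppose that $g$ is regular up to $\infty$, that $\Delta\asymp n\vep$, and that at least $cn$ vertices have $1\le g_i<d_i$. With probability at least $1-C(\lambda^{-2}+\theta)$, the graph $\CM(g)$ has a component $\CC$ such that
\begin{itemize}
\item[{\rm(i)}] $|\CC|\le Cn\theta$ and $\sum_{i\in\CC}(d_i-g_i)\ge cn\theta$;
\item[{\rm(ii)}] $\sum_{i\notin\CC}g_i(g_i-2)\le-cn\vep$;
\item[{\rm(iii)}] $(g_i\ind{i\notin\CC})_i$ is regular up to $1/\theta$.
\end{itemize}
\end{Lemma}

\begin{proof}
Define $u_*$ by $\Psi(u_*)=\Delta$. By \eqref{Psi} and \eqref{scaling}, $u_*\asymp\theta=o(1)$. By \eqref{Psi}, there is also $\gamma'>0$ with $t^{\gamma'}\Psi(u)\le\Psi(tu)\le t\Psi(u)$ for $t\ge1$ and $tu\le1/x_0$.

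Inserting this in \eqref{drift} gives $y(u)\ge cn\vep u$ for $u\le u_*$, and $y((1+\delta)u_*)\ge y(u_*)-\delta^2\Delta u_*$. Take $u_1=(1+\delta)u_*$ with $\delta$ a small constant, and let $u_2$ be a large multiple of $u_*$. Then $|y'|\le Cn\vep$ on $[0,u_2]$, and
\begin{equation}\label{shape}
y(u)\ge cn\vep u\ \text{ on }[0,u_1],\qquad y'\le-cn\vep\ \text{ on }[u_1,u_2],\qquad y(u_2)\le-cn\vep\theta .
\end{equation}

Fix a constant $\delta'>0$ that is small compared with the preceding ones. We claim that, outside an event of probability $C(\lambda^{-2}+\theta)$, for all $v\le u_2$,
\begin{equation}\label{event}
|Y(v)-y(v)|+2s(v)\le\delta'n\vep\max(v,1/b),\qquad|U(v)-y'(v)|\le\delta'n\vep .
\end{equation}
Recall that $n\vep\asymp\lambda b^2$, so the bound on $U$ follows from \eqref{conc}. For the first bound, consider the times $v=2^j/b\le2u_2$ with $j\ge0$. By \eqref{conc}, the fluctuation of $Y$ up to time $v$ is too large with probability at most $Cb^3/(n^2\vep^2v)\le C2^{-j}\lambda^{-2}$. By \eqref{surplus}, $\expec s(v)\le Cn\vep v^2$, so $s(v)$ is too large with probability at most $Cv$. Summing over $j$ proves the claim.

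On \eqref{event}, we have $A>0$ throughout $[1/b,u_1]$, by \eqref{active} and \eqref{shape}. Let $\CC$ be the component explored during this interval. It starts at a time $v_0\le1/b$ and ends at a time $v_1>u_1$. We have $v_1\le u_2$, since otherwise
\[
0<A(u_2)\le2+Y(u_2)-Y(v_0-)\le2-cn\vep\theta+Cn\vep/b<0,
\]
where we used $b\theta\ge c\lambda$. As $y'(0)-y'(v_0)\le Cb^2$,
\[
\sum_{i\notin\CC}g_i(g_i-2)=U(v_1)+U(0)-U(v_0-)\le-cn\vep+Cb^2+2\delta'n\vep .
\]
This proves (ii).

For the other two claims we use $\{i:1/b<\xi_i\le u_1\}\subseteq\CC\subseteq\{i:\xi_i\le u_2\}$. By Chebyshev's inequality, (i) fails with probability at most $C/(n\theta)\le C\lambda^{-2}$. For $x_0\le x\le1/\theta$, the sum $\sum_{d_i\le x}(g_i)_3\ind{\xi_i>u_2}$ has mean at least $cS(x)$ and variance at most $x^3S(x)$. Since $S(x)\ge cxn\phi(1/x)\ge cxn\vep$, it is below half its mean with probability at most $Cx^2/(n\vep)$. Summing over $x=2^jx_0\le1/\theta$ gives $C/N(\vep)\le C\lambda^{-3}$, and (iii) follows.
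\end{proof}

\subsection{All scales}

Fix $k_0\le k\le K$. For a component $\CC$ of $G(p_k)$, let $H(\CC)$ be $G(p_{k+1})$ with the vertices of $\CC$ deleted. Let $g'$ be its degree sequence, extended by zero on $\CC$. Call $\CC$ \emph{good} if it satisfies the bounds in Proposition \ref{prop-giant}(a), if $\nu_{g'}\le1-c\vep_k$, and if $g'$ is regular up to $1/\theta_k$.

We first show that a good component exists. On the event of Lemma \ref{lem-deg}, we can apply Lemma \ref{lem-one} to $g(p_k)$. For $i\notin\CC$ we have $g_i(p_k)\le g_i'\le g_i(p_{k+1})$, so regularity is inherited, and
\[
\sum_ig_i'(g_i'-2)\le-cn\vep_k+\sum_i\big(g_i(p_{k+1})^2-g_i(p_k)^2\big)\le-(c-C\varrho-o(1))\,n\vep_k .
\]
The constants here do not depend on $\varrho$. For small $\varrho$, the component given by Lemma \ref{lem-one} is therefore good.

Now condition on a given vertex set being a component $\CC$ of $G(p_k)$, on its free half-edges, and on the set of half-edges used by $H(\CC)$. This determines whether $\CC$ is good. The conditioning is invariant under permutations of the last set, so $H(\CC)$ is conditionally $\CM(g')$.

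If $\CC$ is good, then by Proposition \ref{prop-paths}(b) and \eqref{theta}, the graph $H(\CC)$ has a path longer than $k^2/\vep_k$ with probability at most $\e^{Ck-ck^2}$. By \eqref{pairs} and Markov's inequality, $H(\CC)$ then satisfies both (b) and (c) of Proposition \ref{prop-giant} with probability at least $1-C/k^2$.

A good component whose complement satisfies (c) has more free half-edges than any other, so it equals $\CC_k$. There is at most one such component, so the expected number of good components is at most $(1-C/k^2)^{-1}\le2$. Hence some good component violates (b) or (c) with probability at most $2C/k^2$. Altogether, (a)--(c) hold for all $k$ outside an event of probability
\[
o(1)+C\sum_{k=k_0}^K\big(\lambda_k^{-2}+\theta_k+k^{-2}\big)=o_{k_0}(1).
\]
Finally, if $\CC_k\not\subseteq\CC_{k+1}$, then $\CC_{k+1}$ is a component of $H_k$. This contradicts (c) at $k$ and (a) at $k+1$. \qed

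\section{Beyond the window: Proof of Proposition \ref{prop-beyond}}\label{sec-beyond}

By (A1) and the Molloy--Reed criterion, applied along subsequences in the form given in \cite{BR}, we have $|T|\ge cn$ whp. Let $\mu$ be the uniform measure on $T\setminus\CC_K$. Since $|\CC_K|=o(n)$ whp, it differs from the uniform measure on $T$ by $o(1)$ in total variation.

If $v\notin\CC_k$ is connected to $\CC_k$, then the MST path from $v$ enters $\CC_k$ through a half-edge that is free at level $p_k$. For each free half-edge $h$ of $\CC_k$, let $\mu_k(h)$ be the $\mu$-mass of the vertices that enter through $h$. Put $Q_k=\sum_h\mu_k(h)^2$.

Permuting the free half-edges of $\CC_k$ does not change the weighted graph obtained by contracting $\CC_k$. Hence $(\mu_k(h))_h$ is exchangeable given $\FF_{p_k}$. In particular, for any $\FF_{p_k}$-measurable set $\mathcal P$ of ordered pairs of distinct free half-edges of $\CC_k$,
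\begin{equation}\label{exch}
\expec\Big[\sum_{(h,h')\in\mathcal P}\mu_k(h)\mu_k(h')\ \Big|\ \FF_{p_k}\Big]\le\frac{|\mathcal P|}{f(\CC_k)(f(\CC_k)-1)} .
\end{equation}

\paragraph{Step 1: After the last scale.}
Call the components of $G(p_K)$ other than $\CC_K$ \emph{pieces}, and condition on $\FF_{p_K}$. By Proposition \ref{prop-giant} and \eqref{theta}, whp $f(\CC_K)\ge n(\log\log n)^{-C}$, paths in pieces have length at most $K^2/\vep_K$, and the pieces satisfy $\sum\vol^2\le n\log^3n$.

Start from a piece and repeatedly absorb the component reached by the lightest edge that leaves the current set. Stop on reaching $\CC_K$ or when no edge leaves. All edges used belong to the minimal spanning forest. By symmetry, the far end of each is uniform among the free half-edges outside the current set. So the procedure lasts more than $j$ steps with probability at most $\exp(-cj(\log\log n)^{-C})$.

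Whp, then, it stops within $\log^2n$ steps from every piece. Components of the full graph that avoid $\CC_K$ therefore have size $o(n)$. Thus $T_K\subseteq T$, and every vertex of $T$ is within distance $\log^5n$ of $T_K$.

Moreover, whp all but $o(n)$ vertices need at most $\sqrt{\log n}$ steps. Two such vertices that enter $\CC_K$ through the same half-edge are joined by a path of pieces with at most $2\sqrt{\log n}$ edges. By \eqref{present}, applied to the free half-edges, the expected number of such pairs is at most
\[
\sum_{0\le j\le2\sqrt{\log n}}(n\log^3n)^{j+1}(C/n)^j=n^{1+o(1)} .
\]
Hence $Q_K\to0$ in probability.

\paragraph{Step 2: Covering.}
The MST path from a vertex of $T_{k+1}$ to $T_k$ lies in $H_k$ except for its last edge. By Proposition \ref{prop-giant}(b) and Step 1,
\begin{equation}\label{haus}
\max_{v\in T}\dist_T(v,T_k)\le Ck^2/\vep_k+\log^5n .
\end{equation}
Let $r=\lceil1/\vep_k\rceil$, and take a maximal set of points of $T_k$ at mutual tree distances greater than $8r$. If it has $M\ge2$ points, then $T_k$ contains $M$ disjoint paths of length $4r$. So $G(p_k)$ has at least $Mr$ vertices that can be prolonged by $r$ edges at each end. By Proposition \ref{prop-paths}(a) with $R=1$ and Markov's inequality, $M>k^2N_k$ has probability at most $C/k^2$ on the event of Lemma \ref{lem-deg}. Summing over $k\ge k_0$ proves (a).

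\paragraph{Step 3: No heavy branches.}
Consider two vertices that enter $\CC_{k+1}$ through different half-edges $h,h'$. If they enter $\CC_k$ through the same half-edge, then $h$ and $h'$ belong to one component of $H_k$. So $Q_k-Q_{k+1}$ is at most the sum of $\mu_{k+1}(h)\mu_{k+1}(h')$ over such pairs.

The bounds (c) at $k$ and (a) at $k+1$ in Proposition \ref{prop-giant} are $\FF_{p_{k+1}}$-measurable. When they hold, \eqref{exch} bounds the conditional mean of this sum by $Ck^2/N_k$. By Markov's inequality, with probability $1-o_{k_0}(1)$ we have $Q_k-Q_{k+1}\le k^4/N_k$ for all $k_0\le k<K$. Since $N_{k+1}\ge(1+\varrho)N_k$, this gives
\begin{equation}\label{Q}
Q_k\le Q_K+Ck^4/N_k .
\end{equation}

If two vertices are within tree distance $1/\vep_k$, then the half-edges through which they enter $\CC_k$ either coincide or are within distance $1/\vep_k$ in $G(p_k)$. By \eqref{pairs}, the expected number of pairs of the second kind is at most $Cn/\vep_k$. By \eqref{exch} and Markov's inequality, with probability $1-o_{k_0}(1)$ they carry mass at most $k^2/N_k$ for every $k\ge k_0$. Together with \eqref{Q} and Step 1, this proves (b).

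\paragraph{Step 4: Proof of \eqref{approx}.}
By \eqref{haus}, it suffices to compare $\mu_k$ with the uniform measure $\upsilon_k$ on the free half-edges of $\CC_k$. Partition these half-edges, in an $\FF_{p_k}$-measurable way, into the least possible number $M$ of classes of diameter at most $\delta a$ in $T_k$. Since $T_k$ is a subtree of $T$, part (a) shows that $M$ is bounded in probability, uniformly in large $k$.

Condition on $\FF_{p_k}$ and on the multiset of values of $\mu_k$, whose sum is one with probability $1-o_k(1)$. For a class $B$, the variable $\mu_k(B)$ is then the sum of a sample drawn without replacement. It has mean $\upsilon_k(B)$ and variance at most $Q_k$. So $\sum_B|\mu_k(B)-\upsilon_k(B)|$ has conditional mean at most $M\sqrt{Q_k}$, which is small by \eqref{Q}. The rescaled Prokhorov distance between $\mu_k$ and $\upsilon_k$ is at most $\delta$ plus this sum, and $\delta$ is arbitrary. \qed

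\section{Inside the window: Proof of Proposition \ref{prop-window}}\label{sec-window}

\subsection{Convergence of the masses}

Put $m=(\nu-1)\ell/b$, so that $m\asymp n/b$ and $m^2\asymp na$. The \emph{mass} of a component is $f(\CC)/m$. The next lemma follows the method of \cite{Ald97,AL}. Versions for the two main degree regimes are in \cite{DHLS1,DHLS2}, and we include a proof under our assumptions.

\begin{Lemma}[Cluster masses]\label{lem-mass}
For fixed $\lambda<0$, the ordered masses of the components of $G^\lambda$ converge in distribution in $\ell^2$. The limit is almost surely non-zero, and its law depends only on $\bb$ and $\lambda$.
\end{Lemma}

\begin{proof}
Condition on $g=g(p(\lambda))$ and run the exploration of Section \ref{sec-explore}. Put $\hat b=p_cb$, $r_i=g_i/\hat b$ and $\hat r_i=(g_i-2)/\hat b$, and rescale time by $\hat\xi_i=\hat b\,\xi_i$. By Lemma \ref{lem-deg} we may assume that
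\[
r_i\to\beta_i,\qquad\sum_i\hat r_ir_i\to\lambda,\qquad\sum_i\hat r_i^2r_i\to1,\qquad\sum_i\hat r_ir_i^2\to1 .
\]
We claim that $Y(t/\hat b)/\hat b$ converges in the Skorokhod topology to the thinned L\'evy process
\begin{equation}\label{levy}
\Sp_t=\lambda t+\sqrt\kappa\,B_t-\tfrac12\kappa t^2+\sum_i\beta_i\big(\ind{E_i\le t}-\beta_it\big).
\end{equation}
Here $B$ is a Brownian motion, and the $E_i$ are independent exponential variables with rates $\beta_i$, independent of $B$. The series converges locally uniformly in probability since $\bb\in\ell^3$; see \cite{AL}.

To see the claim, write
\[
Y(t/\hat b)/\hat b=t\sum_i\hat r_ir_i+\sum_i\hat r_i\big(\ind{\hat\xi_i\le t}-r_it\big),
\]
and let $i_n\to\infty$ slowly. The terms with $i\le i_n$ converge to the series in \eqref{levy}. The others are independent of these and sum to a martingale minus $\sum_{i>i_n}\hat r_ir_i(t-\hat\xi_i)_+$. The martingale has jumps $o(1)$ and bracket $\sum_{i>i_n}\hat r_i^2r_i\min(t,\hat\xi_i)\to\kappa t$, so it converges to $\sqrt\kappa B$. The subtracted sum converges to $\kappa t^2/2$, by its mean and variance. This proves the claim.

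By \eqref{surplus}, $s(t/\hat b)=\Op(1)$. The mass discovered by rescaled time $t$ is $m^{-1}\sum_i(d_i-g_i)\ind{\hat\xi_i\le t}$. It has mean $t+o(1)$ by Lemma \ref{lem-deg}, and variance $O(b^2/m^2)=o(1)$. So it converges to $t$ locally uniformly.

Let $I_t=\inf_{v\le t}\Sp_v$. It is continuous, and it tends to $-\infty$ because $\lambda<0$. We claim that, on each open interval on which $I$ is constant, $\Sp-I$ is locally bounded away from zero. Realise $E_i$ as the first point of a Poisson process $P_i$. The increments of $\Sp$ are then at most those of the L\'evy process $\lambda t+\sqrt\kappa B_t+\sum_i\beta_i(P_i(t)-\beta_it)$. The latter has negative mean and no negative jumps, so it takes negative values immediately \cite[Chapter VII]{Ber}. For rational $q$, let
\[
\sigma_q=\lim_{j\to\infty}\inf\{t\ge q:\Sp_t<I_q+1/j\}.
\]
Quasi-left continuity gives $\Sp_{\sigma_q}\le I_q$. By the strong Markov property, $I$ decreases immediately after $\sigma_q$. So $\sigma_q$ is not interior to an interval of constancy, which proves the claim.

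By \eqref{active}, components end exactly when $Y-2s$ first hits $-2,-4,\dots$. Under a Skorokhod coupling, therefore, every open interval on which $I$ is not constant eventually contains an end time. By the claim, a compact subset of an open interval of constancy eventually contains none. Thus, in bounded time, the macroscopic masses converge to the lengths of the maximal intervals of constancy of $I$. Such intervals exist, since $\Sp$ has a jump or a Brownian part.

It remains to control the $\ell^2$ tail. Components of mass at most $\delta$ completed by time $t$ contribute at most $\delta(t+o(1))$ to the sum of squares. Let $v$ be the first end time after $t/\hat b$, so that $v=\Op(1/b)$. The unexplored graph at time $v$ is a configuration model. By \eqref{conc}--\eqref{Psi} and \eqref{scaling}, we have $U(v)\le-ct^\gamma b^2$ with probability $1-o_t(1)$, and then its parameter $\nu_g$ is at most $1-ct^\gamma/a$. By (W1), whp no path is longer than $n^{2/5}$. By \eqref{pairs}, the shorter paths contribute at most $Cnat^{-\gamma}/m^2\le Ct^{-\gamma}$ to the expected sum of its squared masses. This gives convergence in $\ell^2$.
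\end{proof}

\subsection{Contracting the subcritical clusters}\label{sec-blobs}

Fix $\lambda>0$ and $L>0$. We call the components of $G^{-L}$ \emph{blobs}, and number them by decreasing mass $x_1^n\ge x_2^n\ge\cdots$. Condition on $G^{-L}$. By Lemma \ref{lem-mass} and Skorokhod's representation, we may assume that $x^n\to x\ne0$ in $\ell^2$.

There are $(1+o(1))(1-p_c)\ell$ free half-edges. Whp, $(t+o(1))p_c\ell/(2a)$ edges arrive in the next $t$ units of time, uniformly for $t\le L+\lambda$. We condition on their arrival times as well. Note that $p_c/(a(1-p_c)^2\ell)=1/m^2$. This has two consequences.
\begin{itemize}
\item For fixed $R$, the edges between blobs $i<j\le R$ arrive, in the limit, as independent Poisson processes with rates $x_ix_j$.
\item Any $j$ disjoint pairs of free half-edges have all arrived by time $\lambda$ with probability at most $(C_1/m^2)^j$, where $C_1=2(L+\lambda)$.
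\end{itemize}

Let $\omega_R=\sum_{i>R}(x_i^n)^2$. Take $R'\ge R$, with $R$ so large that $C_1\omega_R\le1/2$. Summing the second bound over paths of blobs whose interior blobs have index above $R$ gives a convergent geometric series. We obtain the following bounds for $G^\lambda$, where $C_R$ depends on $R$, $x$ and $C_1$.
\begin{itemize}
\item[(B1)] The components that avoid the first $R$ blobs have expected sum of squared masses at most $2\omega_R$.
\item[(B2)] A blob $i>R$ is connected to one of the first $R$ blobs with probability at most $C_Rx_i^n$. The blobs $i>R'$ so connected thus have expected total mass at most $C_R\omega_{R'}$.
\item[(B3)] The probability that some path of blobs between two of the first $R$ blobs visits a blob $i>R'$ is at most $C_R\omega_{R'}$.
\end{itemize}
Each blob with $x_i>0$ loses only a fraction $o(1)$ of its free half-edges by time $\lambda$. So (B1) and (B2) show that the mass of $\CC^\lambda$ is bounded away from $0$ and $\infty$ in probability.

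Let $h_1,\dots,h_q$ be independent uniform free half-edges of $\CC^\lambda$, and let $D_{ij}$ be the distance between $h_i$ and $h_j$ in $T^\lambda$. Let $J_{ij}^L$ be the number of edges on the path between them that arrive during $(-2L,-L]$.

\begin{Lemma}[Convergence of the counts]\label{lem-counts}
For fixed $L$ and $q$, the array $(J_{ij}^L)$ converges in distribution, to a law that depends only on $\bb$, $\lambda$, $L$ and $q$. The number of edges on these paths that arrive after time $-2L$ is $\Op(1)$.
\end{Lemma}

\begin{proof}
Use the blobs at time $-2L$. Contracting them turns the MST into the MST of the graph of blobs. The MST path between two blobs is the path whose weights, listed in decreasing order, are lexicographically least. It is thus determined by the collection of all paths between them.

Fix a tolerance. By (B1), choose $R_1$ so that the components avoiding the first $R_1$ blobs are negligible in the choice of $\CC^\lambda$. By (B2), choose $R_2$ so that blobs beyond $R_2$ carry negligible mass in the other components. By (B3), choose $R_3$ so that, with probability close to one, all paths between the first $R_2$ blobs stay among the first $R_3$.

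Up to the tolerance in total variation, the contracted paths then come from the following experiment. Take the graph on the first $R_3$ blobs, and give mass zero to the blobs beyond $R_2$. Choose a component proportionally to its squared mass, and $q$ blobs in it proportionally to their masses. Take the MST paths between them. This experiment involves finitely many blobs, so it converges to its version with masses $x_i$ and Poisson edges. Letting the tolerance tend to zero proves both claims.
\end{proof}

\subsection{Recovering the distances}

\begin{Lemma}[Counts measure length]\label{lem-length}
For every $\delta>0$, we have $\prob(|J_{ij}^L/L-D_{ij}/a|>\delta)=o_L(1)$.
\end{Lemma}

\begin{proof}
We first show that, with probability $1-o_L(1)$, the component $\CC^\lambda$ contains no cycle of $G^{-L}$. Fix a small $\delta'>0$. Cycles longer than $\delta'a$ are excluded by (W2).

For shorter cycles, use (W1) to choose $B$ so that, with probability close to one, no path of $G^\lambda$ is longer than $Ba$. Count the subgraphs of $G^\lambda$ that consist of a cycle with $j$ edges and a path with $i\ge0$ edges from the cycle to a vertex $v$, giving each the weight $d_v$. By \eqref{present}, the expected count is at most $C\nu_g^{i+j}b^3/n$. Sum this over $j\le\delta'a$ and $i\le Ba$. The vertices within distance $Ba$ of a short cycle then have expected volume at most
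\[
C_{B,\lambda}\,\delta'a^2b^3/n\le C'_{B,\lambda}\,\delta'm .
\]
The mass of $\CC^\lambda$ is bounded below in probability. So $\CC^\lambda$ is unlikely to contain a short cycle when $\delta'$ is small.

Now condition on the unweighted graph $G^{-L}$, on the number of edges of $G^{-2L}$, on the later edges with their weights, and on $\CC^\lambda,h_1,\dots,h_q$. The edges that arrived during $(-2L,-L]$ are then a uniform subset of the edges of $G^{-L}$, whp of density $(1+o(1))L/a$.

If $\CC^\lambda$ contains no cycle of $G^{-L}$, then $T^\lambda$ contains all edges of $G^{-L}$ in $\CC^\lambda$, and it is determined by the conditioning. So $J_{ij}^L$ is hypergeometric. By the last claim of Lemma \ref{lem-counts}, its mean is $(1+o(1))L(D_{ij}-\Op(1))/a$. Its variance is at most its mean. Since $D_{ij}/a$ is tight by (W1) and does not depend on $L$, Chebyshev's inequality completes the proof.
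\end{proof}

By Lemmas \ref{lem-counts} and \ref{lem-length}, the matrix $(D_{ij}/a)_{i,j\le q}$ converges in distribution, to a law that depends only on $\bb$, $\lambda$ and $q$.

\subsection{No long empty branches}

Let $T^\lambda(q)$ be the subtree of $T^\lambda$ spanned by $h_1,\dots,h_q$.

\begin{Lemma}[The samples span the tree]\label{lem-leaf}
For every $\delta>0$, the probability that some vertex of $T^\lambda$ is at distance more than $5\delta a$ from $T^\lambda(q)$ is $o_q(1)$.
\end{Lemma}

\begin{proof}
Each choice below is made so that the stated event has probability as close to one as we wish, for large $n$.

By (W2), choose $L$ so that all paths in $G^{-L}$ are shorter than $\delta a/2$. Call an edge \emph{late} if it arrives during $(-L,\lambda]$. Given the unweighted graph $G^\lambda$, the late edges form a uniform subset of density $O(1/a)$. By (W1), we can therefore choose $B$ so that at most $B$ late edges can be prolonged by $\delta a/2$ edges at each end.

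Any path of length at least $5\delta a$ in $G^\lambda$ has a late edge in its second fifth and another in its fourth fifth. There are at most $B$ late edges from the one to the other. So the path has a stretch of at least $\delta a/(2B)$ edges that lies in one blob of $G^{-L}$ and has a late edge at both ends.

Call a blob \emph{long} if it contains a path of that length. By (W1) there are $\Op(1)$ long blobs. By (B1), we can choose $R$ with $x_R>0$ so that $\CC^\lambda$ contains one of the first $R$ blobs. By (B2) and a union bound over the long blobs, we can then choose $\delta'>0$ so that every long blob in $\CC^\lambda$ has mass at least $\delta'$. The mass of $\CC^\lambda$ is tight, so for large $q$ each of these blobs contains a sample.

Suppose that $v$ is at distance more than $5\delta a$ from $T^\lambda(q)$. The tree path from $v$ to $T^\lambda(q)$ crosses a long blob and then a late edge. The blob spans a subtree of $T^\lambda$ with no late edges, so this late edge separates the whole blob from $T^\lambda(q)$. This is impossible, since the blob contains a sample.
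\end{proof}

\paragraph{Completion of the proof of Proposition \ref{prop-window}.}
We conclude as in \cite{Ald93}. Equip $T^\lambda(q)$ with the empirical measure of the samples. When its edges are viewed as intervals, it is a continuous function of the matrix $(D_{ij})$. So $a^{-1}T^\lambda(q)$ converges in distribution, to a law that depends only on $\bb$, $\lambda$ and $q$.

By Lemma \ref{lem-leaf}, it is close to $a^{-1}T^\lambda$ in Hausdorff distance for large $q$. In particular, the covering numbers of $a^{-1}T^\lambda$ are tight. The law of large numbers on the cells of a finite partition then shows that the two measures are also close for large $q$, uniformly in large $n$. The approximation principle of Section \ref{sec-completion} completes the proof. \qed

\end{document}
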